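\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\K}{\mathsf K}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Quasi-invariance for McKean--Vlasov diffusions]{Quasi-invariance for McKean--Vlasov diffusions with common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

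\begin{abstract}
We consider $N$ weakly interacting diffusions on a torus of any dimension, each driven by its own Brownian motion and by a random vector field common to all. The interaction is smooth but otherwise arbitrary, and the common noise is non-degenerate but may be arbitrarily weak. We prove a log-Harnack inequality for the empirical measure with a constant independent of $N$. The unlabelled system therefore mixes in total variation in a time bounded in $N$, even if it has a phase transition without the common noise. For the limiting diffusion on the space of probability measures, we prove quasi-invariance under every change of the initial state, the strong Feller property and exponential ergodicity. Propagation of chaos holds uniformly in time. Quasi-invariance is deduced from a Harnack inequality, as in \cite{BGM} for Kolmogorov diffusions.
\end{abstract}

\maketitle
\tableofcontents

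\section{Introduction}

On an infinite-dimensional space there is no Lebesgue measure against which to test the regularity of a diffusion. One can ask instead whether its laws at a fixed time, started from different points, are mutually absolutely continuous. This question is of particular interest on the space of probability measures, where diffusions arise as limits of particle systems in a shared random environment. There the noise has to preserve mass and positivity, and so it is multiplicative and acts by transport.

Let $\T=\R^d/\mathbb Z^d$ and let $\cP$ be the space of probability measures on $\T$. We study the particle system
\begin{equation}\label{e.part}
dX^i_t=b(X^i_t,\mu^N_t)\,dt+\sqrt2\,dB^i_t+\sum_{\alpha}\sigma_\alpha(X^i_t)\,dW^\alpha_t,
\qquad \mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t},
\end{equation}
where the $B^i$ and $W^\alpha$ are independent Brownian motions. The sequence $W=(W^\alpha)$ is the \emph{common noise}. As $N\to\infty$ the empirical measure converges to the solution of the conditional McKean--Vlasov equation
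\begin{equation}\label{e.mkv}
dX_t=b(X_t,\mu_t)\,dt+\sqrt2\,dB_t+\sum_{\alpha}\sigma_\alpha(X_t)\,dW^\alpha_t,
\qquad \mu_t=\Law(X_t\mid W);
\end{equation}
see \cite{KX,CG}. Both $\mu^N_t$ and $\mu_t$ are Markov processes in $\cP$, and we write $P^N_t$ and $P_t$ for their transition kernels.

Without common noise, $\mu_t$ is deterministic and may have several stationary states \cite{Dawson,CGPS}. The mixing time of the particle system is then unbounded in $N$. Two problems have motivated much of the work on common noise. The first is to show that it has a smoothing effect on functions on $\cP$. The second is to show that it restores ergodicity.

In the present paper we solve both problems for \eqref{e.mkv} in every dimension. We assume that $b$ is smooth and that the common noise excites each Fourier mode with at least a polynomially small amplitude. No convexity, gradient structure, or relation between the sizes of $b$ and $\sigma$ is required. Writing $H$ for relative entropy and $\cW_2$ for the Wasserstein distance, we will prove that for every $t>0$
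\[
H\big(P_t(\nu,\cdot)\,\big|\,P_t(\mu,\cdot)\big)\leqslant C_t\,\cW_2(\mu,\nu)^2,
\qquad
H\big(P^N_t(\nu,\cdot)\,\big|\,P^N_t(\mu,\cdot)\big)\leqslant C_t .
\]
The first bound holds for all $\mu,\nu\in\cP$. The second holds for all empirical measures of $N$ points, and $C_t$ does not depend on $N$. Both are log-Harnack inequalities in the sense of \cite{RW}.

We now describe the closest earlier work. Marx \cite{Marx} proved a gradient estimate for a diffusion of the type \eqref{e.mkv} on the circle, without interaction and for regular initial measures. Delarue and Hammersley \cite{DH} constructed a strong Feller diffusion on $\cP(\R)$ by rearranging a stochastic heat equation. Both arguments use quantile functions and are one-dimensional. Dirichlet forms give other diffusions on $\cP$ in higher dimension, see for example \cite{DS}. The log-Harnack inequality of \cite{Wang18} concerns the law of one particle, and not the law of a random measure.

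Concerning ergodicity, \cite{DMT} treats a common noise that is constant in space, for a special class of confining and interaction forces. The paper \cite{GGM} treats divergence-free common noise that is mixing and sufficiently strong. In \cite{ABKO} the noise is added to the Fokker--Planck equation, whose solution then leaves $\cP$. Without common noise, uniform-in-time propagation of chaos needs stability assumptions on the limit equation, see \cite{DT}. As far as we know, neither of the two displayed inequalities was known in any dimension, and neither was a bound on the mixing time of \eqref{e.part} that is uniform in $N$.

In seeking a dimension-free Harnack inequality we follow the work of Baudoin, Gordina and Melcher \cite{BGM} on Kolmogorov diffusions; see also \cite{DG,BGHKM}. They differentiate a gradient form with time-dependent coefficients along the semigroup, after multiplying it by a weight that degenerates at the final time. This gives a Harnack inequality with a dimension-free constant, and hence quasi-invariance under changes of the initial state. Our computation also has a time-dependent weight. The quantity to be differentiated is the relative entropy of two solutions of \eqref{e.mkv}, which the common noise leaves unchanged because it acts by diffeomorphisms. Its dissipation is the Fisher information plus a time-dependent multiple of a form built from the $\sigma_\alpha$, and the weight blows up at the final time. As in \cite{LR}, the control acts on low frequencies and the diffusion removes the high ones. To treat the particles we then need to forget their labels at a cost that is bounded in $N$. This rests on two estimates for permanents, one from \cite{HNW} and one that follows from the van der Waerden inequality.

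Section \ref{s.finite} contains the entropy computation and the results for particle systems. Theorem \ref{t.harnack} is the log-Harnack inequality and Theorem \ref{t.mix} is the bound on the mixing time. Section \ref{s.infinite} deals with the diffusion on $\cP$. Theorem \ref{t.qi} gives quasi-invariance, smoothing and ergodicity, and Theorem \ref{t.chaos} gives uniform-in-time propagation of chaos. Example \ref{ex} describes a class of models to which the results apply, and Remark \ref{r.limits} records what the method does not give.

\section{Log-Harnack inequality for finite-dimensional diffusions}\label{s.finite}

We first study a single particle and then systems of particles. For a measure or a vector field $m$ on $\T$, put
\[
\|m\|_{-s}^2=\sum_{k\in\mathbb Z^d}(1+|k|^2)^{-s}|\hat m(k)|^2 .
\]
We identify a measure with its density when it has one. The following assumptions are in force throughout.

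\begin{assumption}\label{A1}
There are $\ell>1+d/2$ and $L>0$ such that for all $\mu,\nu\in\cP$
\[
\|b(\cdot,\mu)\|_{C^2}\leqslant L,\qquad \|b(\cdot,\mu)-b(\cdot,\nu)\|_\infty\leqslant L\|\mu-\nu\|_{-\ell}.
\]
\end{assumption}

\begin{assumption}\label{A2}
We have $\sum_\alpha\|\sigma_\alpha\|_{C^5}^2<\infty$, and there are $s,c_0>0$ such that for every continuous vector field $m$
\[
\sum_\alpha\Big(\int_\T\sigma_\alpha\cdot m\,dx\Big)^2\geqslant c_0\|m\|_{-s}^2 .
\]
\end{assumption}

Constants $C,c>0$ may change from line to line and depend only on $d$, $\ell$, $L$ and $(\sigma_\alpha)$. Any further dependence is shown by a subscript. No constant depends on $N$. Total variation is normalized to be at most $1$. The condition on $\ell$ gives
\[
\|\mu-\nu\|_{-\ell}\leqslant C\min\big(\cW_2(\mu,\nu),\|\mu-\nu\|_\TV\big).
\]
Thus \eqref{e.part} and \eqref{e.mkv} have Lipschitz coefficients and unique strong solutions. We write $\mu_t=S_t(\mu_0,W)$ for the solution of \eqref{e.mkv}.

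We use freely the chain rule, joint convexity, and monotonicity under Markov kernels of relative entropy, as well as Pinsker's inequality and the bound
\begin{equation}\label{e.DV}
\int g\,d\pi\leqslant H(\pi|\pi')+\log\int e^g\,d\pi'.
\end{equation}
We also use a standard consequence of Girsanov's theorem, see \cite[Proposition 1]{Lehec}. If $h$ is an adapted $\ell^2$-valued process with $\E\int|h|^2<\infty$, and $\widetilde W=W+\int_0^\cdot h$, then
\begin{equation}\label{e.Follmer}
H\big(\Law(\widetilde W)\,\big|\,\Law(W)\big)\leqslant\frac12\,\E\int|h_v|^2\,dv .
\end{equation}

\subsection{One particle in a frozen common noise}\label{s.frozen}

By \cite[Theorem 4.6.5]{Kunita}, the equation $d\phi=\sum_\alpha\sigma_\alpha(\phi)\,dW^\alpha$ generates a continuous flow $\phi_{u,v}$ of $C^4$ diffeomorphisms of $\T$. Let $\beta_v(x)$ be a drift adapted to $W$, and suppose that
\[
dX_v=\beta_v(X_v)\,dv+\sqrt2\,dB_v+\sum_\alpha\sigma_\alpha(X_v)\,dW^\alpha_v,\qquad v\geqslant u.
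\]
Put $\psi_v=\phi_{u,v}^{-1}$. By the It\^o--Wentzell formula, $Y_v=\psi_v(X_v)$ solves
\begin{equation}\label{e.Y}
dY_v=\big(D\psi_v\,\beta_v+\Delta\psi_v\big)(\phi_{u,v}(Y_v))\,dv+\sqrt2\,D\psi_v(\phi_{u,v}(Y_v))\,dB_v .
\end{equation}
Once $W$ is fixed, this is an ordinary elliptic diffusion, with generator
\[
f\mapsto\big[(\Delta+\beta_v\cdot\nabla)(f\circ\psi_v)\big]\circ\phi_{u,v}.
\]
We call $\phi_{u,v}(Y_v)$ the \emph{frozen diffusion with drift $\beta$}. For almost every $W$ it is defined for all initial laws and all continuous drifts that are locally bounded in $C^2(\T)$. Its law is the conditional law of $X$ given $W$. The same description applies to systems of particles.

Girsanov's theorem applies to \eqref{e.Y} for fixed $W$. If an adapted process $\gamma$ is added to the drift of a frozen diffusion and the initial law is unchanged, then
\begin{equation}\label{e.Gir}
H(\text{new path law}\mid\text{old path law})\leqslant\frac14\,\E\Big[\int|\gamma_v|^2\,dv\,\Big|\,W\Big].
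\end{equation}

For a positive probability density $\rho\in C^1(\T)$, let
\[
\kappa(\rho)=\max\big(\|\rho\|_\infty+\|\nabla\rho\|_\infty,\ 1/\min\rho\big)\geqslant1 .
\]
We need the following classical facts. Consider a diffusion on $\T$ with generator $\mathsf a_v:\nabla^2+\mathsf b_v\cdot\nabla$, $0\leqslant v\leqslant1$. Assume that the coefficients are continuous, $\mathsf a_v\geqslant\Lambda^{-1}I$, and $\|\mathsf a_v\|_{C^3}+\|\mathsf b_v\|_{C^2}\leqslant\Lambda$. For $v>0$ its law $\rho_v$ is a positive classical solution of the forward equation, and
\begin{equation}\label{e.par}
\kappa(\rho_v)\leqslant e^{C_\Lambda/v},\qquad \kappa(\rho_v)\leqslant C_\Lambda\,\kappa(\rho_0).
\end{equation}
The first bound holds for every initial law. It follows from the two-sided Gaussian bounds and the gradient bound for the fundamental solution \cite{Aronson,Friedman,MPZ}. The second is the maximum principle, applied to $\rho$ and to $\rho^2+|\nabla\rho|^2$.

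\begin{lemma}\label{l.K}
Let $0\leqslant u<u+\delta\leqslant t\leqslant1$. There is a random variable $\K\geqslant1$, depending only on the increments of $W$ on $[u,t]$, with $\E\K^p\leqslant C_{p,\delta}$ for all $p$, and with the following property. Let $\rho_v$ be the law of a frozen diffusion on $[u,t]$, with any initial law and any continuous drift satisfying $\|\beta_v\|_{C^2}\leqslant L$. Then $\kappa(\rho_v)\leqslant\K$ for all $v\in[u+\delta,t]$.
\end{lemma}

\begin{proof}
Let $\tau_0=u$. Let $\tau_{j+1}$ be the first time $v>\tau_j$ at which either $v=\tau_j+1$, or $\|D\phi_{\tau_j,v}\|_{C^3}+\|D\phi_{\tau_j,v}^{-1}\|_{C^3}$ reaches twice its initial value. The increments $\tau_{j+1}-\tau_j$ are independent, identically distributed and positive. Put $n=\min\{j:\tau_j\geqslant t\}$. For every $\lambda>0$,
\[
\mathbb P(n>j)\leqslant e^{\lambda}\big(\E e^{-\lambda(\tau_1-\tau_0)}\big)^j .
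\]
The expectation on the right tends to $0$ as $\lambda\to\infty$, so $n$ has exponential moments of all orders.

On $[\tau_j,\tau_{j+1}]$ we use \eqref{e.Y} with the flow restarted at $\tau_j$. Then \eqref{e.par} holds with a deterministic $\Lambda$, and the change of variables alters $\kappa$ by at most a deterministic factor. The times $\tau_j$ cut $[u,v]$ into at most $n$ pieces, one of which has length at least $\delta/n$. We apply the first bound in \eqref{e.par} on that piece and the second bound on each later piece. This gives $\kappa(\rho_v)\leqslant e^{Cn/\delta}=:\K$.
\end{proof}

\subsection{Steering the conditional law}

For positive probability densities $\mu,\nu\in C^1(\T)$, set $r=\mu/\nu$ and $m=\nu\nabla r$, and define
\[
I(\mu|\nu)=\int\frac{|\nabla r|^2}{r}\,d\nu,\qquad
D(\mu|\nu)=\sum_\alpha\Big(\int\sigma_\alpha\cdot m\,dx\Big)^2 .
\]
The Cauchy--Schwarz inequality gives $\|m\|_{L^1}^2\leqslant I(\mu|\nu)$. The next lemma shows that the constant in the log-Sobolev inequality becomes as small as we like if a large multiple of $D$ is added to $I$.

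\begin{lemma}\label{l.interp}
There are constants $A,q\geqslant1$ such that for all such $\mu,\nu$ and all $\lambda\geqslant1$,
\[
\lambda H(\mu|\nu)\leqslant I(\mu|\nu)+A\big(\kappa(\nu)\lambda\big)^q\,D(\mu|\nu).
\]
\end{lemma}

\begin{proof}
Write $H,I,D,\kappa$ for these quantities. Let $\Ent$ be the entropy functional of Lebesgue measure and let $T_\varepsilon=e^{\varepsilon\Delta}$. As in \cite{HS},
\[
H=\min_{c>0}\int\Big(r\log\frac rc-r+c\Big)d\nu\leqslant\kappa\Ent(r),
\]
because the integrand is nonnegative. Fisher information decreases along the heat flow on $\T$, so
\[
\Ent(r)-\Ent(T_\varepsilon r)\leqslant\varepsilon\int\frac{|\nabla r|^2}{r}\,dx\leqslant\varepsilon\kappa I .
\]
We have $\Ent(f)\leqslant\operatorname{Var}(f)/\int f$ and $\int r\,dx\geqslant1/\kappa$. The Poincar\'e inequality therefore gives $\Ent(T_\varepsilon r)\leqslant\kappa\|T_\varepsilon\nabla r\|_{L^2}^2$. Altogether,
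\[
H\leqslant\kappa^2\varepsilon I+\kappa^2\|T_\varepsilon(m/\nu)\|_{L^2}^2 .
\]
Let $\varepsilon,\delta\in(0,1]$, let $\zeta$ be a vector field with $\|\zeta\|_{L^2}=1$, and put $\chi=(T_\varepsilon\zeta)/\nu$. Then $\|\chi\|_{L^2}\leqslant\kappa$ and $\|\nabla\chi\|_\infty\leqslant C\kappa^3\varepsilon^{-(d+2)/4}$. Hence
\begin{align*}
\int\zeta\cdot T_\varepsilon(m/\nu)&=\int T_\delta m\cdot\chi+\int m\cdot(\chi-T_\delta\chi)\\
&\leqslant C\kappa\,\delta^{-s/2}\|m\|_{-s}+C\kappa^3\varepsilon^{-(d+2)/4}\sqrt{\delta I}.
\end{align*}
By Assumption \ref{A2} there is $C_*\geqslant1$ such that
\[
H\leqslant\big(\kappa^2\varepsilon+C_*\kappa^8\varepsilon^{-(d+2)/2}\delta\big)I+C_*\kappa^4\delta^{-s}D .
\]
It remains to choose $\varepsilon=(2\kappa^2\lambda)^{-1}$ and $\delta=\varepsilon^{(d+2)/2}(2C_*\kappa^8\lambda)^{-1}$.
\end{proof}

We can now show that a shift of the common noise makes two solutions meet exactly.

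\begin{proposition}[Steering]\label{p.steer}
Let $T\in(0,1]$ and $\mu_0,\nu_0\in\cP$. There is an $\ell^2$-valued process $h$, adapted to $W$ and vanishing after time $T$, such that $\widetilde W=W+\int_0^\cdot h$ satisfies $S_T(\mu_0,\widetilde W)=S_T(\nu_0,W)$ almost surely, and
\begin{equation}\label{e.cost}
\E\int_0^T|h_v|^2\,dv\leqslant C_T\,\E\,H\big(S_{T/3}(\mu_0,W)\,\big|\,S_{T/3}(\nu_0,W)\big).
\end{equation}
The right-hand side is bounded by a constant depending only on $T$.
\end{proposition}

\begin{proof}
The last claim follows from Lemma \ref{l.K}, since the relative entropy of two densities with values in $[1/\K,\K]$ is at most $2\log\K$.

Let $\nu_v=S_v(\nu_0,W)$. For $v\leqslant2T/3$ take $h_v=0$ and $\mu_v=S_v(\mu_0,W)$. For $2T/3<v<T$, let $\mu_v$ be the law of the frozen diffusion with drift $b(\cdot,\mu_v)+\sum_\alpha h^\alpha_v\sigma_\alpha$, where
\begin{equation}\label{e.h}
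h^\alpha_v=g_v\int\frac{\dv(\nu_v\sigma_\alpha)}{\nu_v}\,d\mu_v,\qquad g_v=A\big(\kappa(\nu_v)\lambda_v\big)^q .
\end{equation}
Here $\lambda_v=2C_0+2q/(T-v)$, and $C_0$ is fixed below.

This is a fixed point problem for $(\mu_v)$. Fix $W$ and a compact subinterval of $[2T/3,T)$. There the drift is bounded in $C^2$, and it is Lipschitz as a map from total variation to the uniform norm. By \eqref{e.Gir} and Pinsker's inequality, successive Picard iterates satisfy
\[
\|\mu^{(n+1)}_v-\mu^{(n)}_v\|_\TV^2\leqslant C'\int_{2T/3}^v\|\mu^{(n)}_u-\mu^{(n-1)}_u\|_\TV^2\,du
\]
with a finite $C'$ depending on $W$ and the subinterval. So they converge, and the solution is adapted to $W$.

Write $H_v,I_v,D_v,m_v$ for the quantities associated with $(\mu_v,\nu_v)$, for $0<v<T$. Integrating by parts in \eqref{e.h} gives $h^\alpha_v=-g_v\int\sigma_\alpha\cdot m_v$, so $|h_v|^2=g_v^2D_v$. Relative entropy does not change when both measures are pushed forward by $\psi_v$. After this change of variables the two densities solve forward equations with the same diffusion matrix, and the usual dissipation formula applies. In the original variables it reads
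\[
\frac{d}{dv}H_v=-I_v+\int\Big(b(\cdot,\mu_v)-b(\cdot,\nu_v)+\sum_\alpha h_v^\alpha\sigma_\alpha\Big)\cdot m_v\,dx .
\]
Assumption \ref{A1} and Pinsker's inequality give $\|b(\cdot,\mu_v)-b(\cdot,\nu_v)\|_\infty\leqslant C\sqrt{H_v}$. So the term containing $b$ is at most $\frac12I_v+C_0H_v$, and this defines $C_0$. In particular $H_{2T/3}\leqslant e^{C_0}H_{T/3}$. For $v>2T/3$, Lemma \ref{l.interp} gives
\[
\frac{d}{dv}H_v\leqslant C_0H_v-\frac12(I_v+g_vD_v)-\frac12g_vD_v\leqslant-\frac{q}{T-v}H_v-\frac12g_vD_v .
\]
Thus the functional $\varphi(v)=(T-v)^{-q}H_v$ satisfies
\begin{equation}\label{e.weight}
\varphi'(v)\leqslant-\frac12(T-v)^{-q}g_vD_v .
\end{equation}
It follows that $H_v\to0$ as $v\uparrow T$.

Let $\K$ be given by Lemma \ref{l.K} with $u=\delta=T/3$ and $t=T$. Then $g_v\leqslant C\K^q(T-v)^{-q}$, and integrating \eqref{e.weight} yields
\[
\int_0^T|h_v|^2\,dv\leqslant C\K^q\int_{2T/3}^T(T-v)^{-q}g_vD_v\,dv\leqslant C_T\K^qH_{T/3}.
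\]
Since $\K$ is independent of $H_{T/3}$, this proves \eqref{e.cost}.

It remains to check that $\mu_v=S_v(\mu_0,\widetilde W)$ for $v<T$. The right-hand side is well defined, because $\Law(\widetilde W)\ll\Law(W)$ by \eqref{e.Follmer}. The particle $X$ with the controlled drift solves the equation in \eqref{e.mkv} with $\widetilde W$ as its driving noise, and $\mu_v=\Law(X_v|W)$. Stop $h$ when $\int|h|^2$ reaches $R$, and apply Girsanov's theorem. The density is a function of $W$. So under the new measure the shifted noise is a Brownian motion, $W$ is still independent of $(X_0,B)$, and conditional laws given $W$ are unchanged. The strong solution driven by the shifted noise satisfies the same Lipschitz equation as $X$ up to the stopping time, and Gronwall's lemma shows that they agree until then. Letting $R\to\infty$ proves the claim. Finally we let $v\uparrow T$ and use the weak continuity of solutions.
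\end{proof}

\subsection{Particle systems}

We begin with two lemmas on independent random variables.

\begin{lemma}\label{l.conc}
Let $p_1,\dots,p_N\in\cP$, and let $\Psi$ be a measurable map from $\T$ to a separable Hilbert space with $\|\Psi\|\leqslant M$. For every probability measure $F$ on $\T^N$,
\[
\int\Big\|\frac1N\sum_{i=1}^N\Big(\Psi(z_i)-\int\Psi\,dp_i\Big)\Big\|^2dF(z)\leqslant\frac{16M^2}{N}\big(H(F|p_1\otimes\dots\otimes p_N)+\log3\big).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sum, without the factor $1/N$. Its terms have norm at most $2M$. Under the product measure, Hoeffding's inequality in Hilbert space \cite[Theorem 3.5]{Pinelis} gives $\mathbb P(\|\Sigma\|\geqslant u)\leqslant2e^{-u^2/(8NM^2)}$. Hence $\E\exp(\|\Sigma\|^2/(16NM^2))\leqslant3$, and we apply \eqref{e.DV}.
\end{proof}

The \emph{symmetrization} of a measure on $\T^N$ is its average over all permutations of the coordinates. Part (i) of the next lemma, with its proof, is due to Han and Niles-Weed \cite{HNW}. Part (ii) is an estimate in the opposite direction. It combines matrix scaling with the van der Waerden inequality as in \cite{LSW}, and uses the rounding procedure of \cite{AWR}.

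\begin{lemma}[Forgetting the labels]\label{l.perm}
Let $p_1,\dots,p_N$ be probability densities with values in $[1/\kappa,\kappa]$, and let $\rho=\frac1N\sum_ip_i$. Let $G$ be the symmetrization of $p_1\otimes\dots\otimes p_N$. For every probability measure $F$ on $\T^N$,
\begin{itemize}
\item[(i)] $H(F|\rho^{\otimes N})\leqslant2H(F|G)+\kappa^4$;
\item[(ii)] $H(F|G)\leqslant C\kappa^{10}\big(H(F|\rho^{\otimes N})+1\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $a_i=p_i/\rho$, so that $\kappa^{-2}\leqslant a_i\leqslant\kappa^2$ and $\frac1N\sum_ia_i=1$. With $a_{ij}=a_i(z_j)$, the density of $G$ with respect to $\rho^{\otimes N}$ is $\Theta(z)=\per(a_{ij})/N!$.

(i) Let $\Gamma_{ik}=\frac1N\int a_ia_k\,d\rho$. Expanding the square gives
\[
\int\Theta^2\,d\rho^{\otimes N}=\frac{N^N}{N!}\per\Gamma .
\]
The matrix $\Gamma$ is positive semidefinite and doubly stochastic. Its trace is at most $\kappa^2$ and its entries are at least $\kappa^{-2}/N$. So its eigenvalues are $\lambda_1=1$ and $\lambda_2,\dots,\lambda_N\in[0,1-\kappa^{-2}]$. Let $(\xi_i)$ be a circular complex Gaussian vector with covariance $\Gamma$. By Wick's formula and the inequality of arithmetic and geometric means,
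\[
\per\Gamma=\E\prod_i|\xi_i|^2\leqslant N^{-N}\,\E\Big(\sum_i|\xi_i|^2\Big)^N=\frac{N!}{N^N}\sum_{n_1+\dots+n_N=N}\ \prod_k\lambda_k^{n_k}.
\]
The last step uses that $\sum_i|\xi_i|^2$ is a sum of independent exponential variables with means $\lambda_k$. Therefore
\[
\int\Theta\,dG=\int\Theta^2\,d\rho^{\otimes N}\leqslant\prod_{k\geqslant2}(1-\lambda_k)^{-1}\leqslant e^{\kappa^4}.
\]
Now $H(F|\rho^{\otimes N})=H(F|G)+\int\log\Theta\,dF$, and (i) follows from \eqref{e.DV}.

(ii) Fix $z$. Call a nonnegative $N\times N$ matrix \emph{balanced} if every row and every column has mean $1$. By Sinkhorn's theorem \cite{Sinkhorn}, $a_{ij}=e^{u_i+v_j}a'_{ij}$ with $a'$ balanced. The van der Waerden inequality \cite{Egorychev,Falikman} states that $\per a'\geqslant N!$. So $\log\Theta\geqslant\sum u_i+\sum v_j$. For any balanced matrix $(c_{ij})$ we have $\sum c_{ij}\log(c_{ij}/a'_{ij})\geqslant0$. Since also $\sum c_{ij}=\sum a_{ij}$, this gives
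\begin{equation}\label{e.vdW}
-\log\Theta\leqslant\frac1N\sum_{i,j}c_{ij}\log\frac{c_{ij}}{a_{ij}}\leqslant\frac1N\sum_{i,j}\frac{(c_{ij}-a_{ij})^2}{a_{ij}} .
\end{equation}

The columns of $(a_{ij})$ already have mean $1$. Let $R_i=\frac1N\sum_ja_{ij}$ be the row means, and put
\[
\theta_i=\min(1,1/R_i),\qquad y_i=(1-R_i)_+,\qquad y'_j=\frac1N\sum_i(1-\theta_i)a_{ij}.
\]
Both $(y_i)$ and $(y_j')$ have mean $\bar y=\frac1N\sum_i(R_i-1)_+$. Thus
\[
c_{ij}=\theta_ia_{ij}+y_iy'_j/\bar y
\]
is balanced, where the last term is omitted if $\bar y=0$. We have $1-\theta_i\leqslant(R_i-1)_+$, and hence $y_j'\leqslant\kappa^2\bar y$. So $|c_{ij}-a_{ij}|\leqslant\kappa^2|R_i-1|$, and \eqref{e.vdW} gives
\[
-\log\Theta\leqslant\kappa^6\sum_i(R_i-1)^2 .
\]
Apply Lemma \ref{l.conc} to the product measure $\rho^{\otimes N}$ and the map $\Psi=(a_1,\dots,a_N)$, with values in $\R^N$ under the norm $\|x\|^2=\frac1N\sum x_i^2$. It shows that
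\[
\int\sum_i(R_i-1)^2\,dF\leqslant16\kappa^4\big(H(F|\rho^{\otimes N})+\log3\big).
\]
Since $H(F|G)=H(F|\rho^{\otimes N})-\int\log\Theta\,dF$, this proves (ii).
\end{proof}

For $x\in\T^N$ let $\mu_x=\frac1N\sum_i\delta_{x_i}$, and let $\cP_N$ be the set of all such measures. Fix $t\in(0,1]$ and freeze $W$. Let $\mathbb F$ be the path law on $[0,t]$ of the system \eqref{e.part} started at $x$, and let $F^x_W$ be the symmetrization of its marginal at time $t$. Put $\rho_v=S_v(\mu_x,W)$. Let $\mathbb G$ be the path law of $N$ independent frozen diffusions with drift $b(\cdot,\rho_v)$, started at $x_1,\dots,x_N$. By linearity, the average of their laws at time $v$ is $\rho_v$.

The first estimate below is the usual entropy bound in propagation of chaos; compare \cite{JW,Lacker}.

\begin{proposition}\label{p.compare}
Let $\K$ be given by Lemma \ref{l.K} with $u=\delta=t/2$. For almost every $W$,
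\begin{equation}\label{e.comp1}
H(\mathbb F|\mathbb G)\leqslant C,\qquad H(F^x_W|\rho_t^{\otimes N})\leqslant C\K^4,
\end{equation}
and for every symmetric probability measure $F$ on $\T^N$,
\begin{equation}\label{e.comp2}
H(F|F^x_W)\leqslant C\K^{10}\big(H(F|\rho_t^{\otimes N})+1\big).
\end{equation}
\end{proposition}

\begin{proof}
On path space put $U_v=N\|\mu^N_v-\rho_v\|_{-\ell}^2$. By Girsanov's theorem, $d\mathbb F/d\mathbb G=\exp(M_t-\frac12\langle M\rangle_t)$, where $M$ is a $\mathbb G$-martingale and
\[
\langle M\rangle_v=\frac12\int_0^v\sum_i|b(X^i_u,\mu^N_u)-b(X^i_u,\rho_u)|^2\,du\leqslant\frac{L^2}{2}\int_0^vU_u\,du .
\]
Write $H_{[0,v]}$ for the relative entropy of laws restricted to $[0,v]$. Lemma \ref{l.conc} with $\Psi(z)=\delta_z$ gives, for every path law $\mathbb Q$,
\begin{equation}\label{e.U}
\E_{\mathbb Q}U_v\leqslant C\big(H_{[0,v]}(\mathbb Q|\mathbb G)+1\big).
\end{equation}
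We have $H_{[0,v]}(\mathbb F|\mathbb G)=\frac12\E_{\mathbb F}\langle M\rangle_v$, so \eqref{e.U} and Gronwall's lemma give $H(\mathbb F|\mathbb G)\leqslant C$. Let $G$ be the symmetrization of the marginal of $\mathbb G$ at time $t$. Then $H(F^x_W|G)\leqslant C$. By Lemma \ref{l.K}, Lemma \ref{l.perm} applies to $G$ with $\kappa=\K$. Part (i) of that lemma completes the proof of \eqref{e.comp1}.

Now let $F$ be symmetric with $H(F|\rho_t^{\otimes N})<\infty$, and define $d\mathbb Q=\frac{dF}{dG}(X_t)\,d\mathbb G$. The density $dF/dG$ is a symmetric function. So $H(\mathbb Q|\mathbb G)=H(F|G)$, and the symmetrized marginal of $\mathbb Q$ at time $t$ is $F$. Since $\E_{\mathbb G}\exp(-M_t-\frac12\langle M\rangle_t)=1$, \eqref{e.DV} gives $\E_{\mathbb Q}[-M_t-\frac12\langle M\rangle_t]\leqslant H(\mathbb Q|\mathbb G)$. Therefore
\begin{align*}
H(F|F^x_W)\leqslant H(\mathbb Q|\mathbb F)&=H(\mathbb Q|\mathbb G)+\E_{\mathbb Q}\big[-M_t+\tfrac12\langle M\rangle_t\big]\\
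&\leqslant2H(\mathbb Q|\mathbb G)+\E_{\mathbb Q}\langle M\rangle_t\leqslant C\big(H(F|G)+1\big),
\end{align*}
where we used \eqref{e.U} in the last step. Lemma \ref{l.perm}(ii) now gives \eqref{e.comp2}.
\end{proof}

\begin{theorem}[Dimension-free log-Harnack inequality]\label{t.harnack}
Suppose that Assumptions \ref{A1} and \ref{A2} hold. For every $t>0$ there is $C_t<\infty$ such that for all $N\geqslant1$ and all $\mu,\nu\in\cP_N$,
\[
H\big(P^N_t(\nu,\cdot)\,\big|\,P^N_t(\mu,\cdot)\big)\leqslant C_t .
\]
Equivalently, $P_t^N\log f(\nu)\leqslant\log P_t^Nf(\mu)+C_t$ for every bounded Borel function $f\geqslant1$.
\end{theorem}

\begin{proof}
The left-hand side is nonincreasing in $t$, so we may assume $t\leqslant1$. Write $\mu=\mu_x$ and $\nu=\mu_y$. Take $\widetilde W$ from Proposition \ref{p.steer} with $T=t/2$. By \eqref{e.Follmer}, its law has entropy at most $C_t$ relative to the law of $W$. In particular, Proposition \ref{p.compare} holds almost surely with $\widetilde W$ in place of $W$.

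The increments of $\widetilde W$ and $W$ agree after time $t/2$. So the variable $\K$ of that proposition is the same for both, and
\[
S_t(\mu_x,\widetilde W)=S_t(\mu_y,W).
\]
We use \eqref{e.comp2} for $(x,\widetilde W)$ with $F=F^y_W$, and then \eqref{e.comp1} for $(y,W)$. This gives
\[
H(F^y_W|F^x_{\widetilde W})\leqslant C\K^{14}.
\]
Let $Z$ have conditional law $F^y_W$ given $W$, and let $Z'$ have conditional law $F^x_W$ given $W$. By the chain rule and convexity,
\[
H\big(\Law(\widetilde W,Z)\,\big|\,\Law(W,Z')\big)\leqslant H\big(\Law(\widetilde W)\,\big|\,\Law(W)\big)+\E\,H(F^y_W|F^x_{\widetilde W})\leqslant C_t .
\]
The empirical measures of $Z$ and $Z'$ have laws $P^N_t(\nu,\cdot)$ and $P^N_t(\mu,\cdot)$, which proves the entropy bound. The second formulation is equivalent to it by the variational formula for entropy.
\end{proof}

\begin{theorem}[Mixing uniformly in $N$]\label{t.mix}
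Suppose that Assumptions \ref{A1} and \ref{A2} hold. The semigroup $P^N_t$ has a unique invariant probability measure $\Pi^N$. For all $N\geqslant1$, $\mu\in\cP_N$ and $t\geqslant1$,
\[
\|P^N_t(\mu,\cdot)-\Pi^N\|_\TV+H\big(P^N_t(\mu,\cdot)\,\big|\,\Pi^N\big)\leqslant Ce^{-ct}.
\]
\end{theorem}

\begin{proof}
Let $C_1$ be the constant of Theorem \ref{t.harnack} for $t=1$. The inequality $\|\pi-\pi'\|_\TV\leqslant1-\frac12e^{-H(\pi|\pi')}$ of \cite{BH} shows that $P_1^N$ contracts total variation by the factor $1-\frac12e^{-C_1}$. Its unique fixed point $\Pi^N$ is invariant under every $P^N_t$, because these operators commute. The bound in total variation follows.

Let $\varepsilon=\|P^N_{t-1}(\mu,\cdot)-\Pi^N\|_\TV$. There are probability measures $\pi_0,\pi_1,\pi_2$ with
\[
P^N_{t-1}(\mu,\cdot)=(1-\varepsilon)\pi_0+\varepsilon\pi_1,\qquad\Pi^N=(1-\varepsilon)\pi_0+\varepsilon\pi_2 .
\]
Joint convexity then gives $H(P^N_t(\mu,\cdot)|\Pi^N)\leqslant\varepsilon H(\pi_1P_1^N|\pi_2P_1^N)\leqslant\varepsilon C_1$.
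\end{proof}

\section{Infinite-dimensional results}\label{s.infinite}

We now regard $\mu_t=S_t(\mu_0,W)$ as a diffusion on the compact metric space $(\cP,\cW_2)$. Its heat kernel measures are $P_t(\mu_0,\cdot)=\Law(\mu_t)$.

\subsection{Quasi-invariance}

We first estimate the right-hand side of \eqref{e.cost}. This uses only the noise $B$, through the coupling by change of measure of \cite{Wang11,Wang18}.

\begin{lemma}\label{l.init}
For $u\in(0,1]$ and $\mu_0,\nu_0\in\cP$,
\[
\E\,H\big(S_u(\mu_0,W)\,\big|\,S_u(\nu_0,W)\big)\leqslant\frac Cu\,\cW_2(\mu_0,\nu_0)^2 .
\]
\end{lemma}

\begin{proof}
Write $\mu_v,\nu_v$ for the two solutions and $w=\cW_2(\mu_0,\nu_0)$. Lift the coefficients periodically to $\R^d$. Choose $X_0,X_0'$, independent of $(B,W)$, whose projections have laws $\mu_0,\nu_0$ and for which $\E|X_0-X_0'|^2=w^2$. Solving \eqref{e.mkv} from these two points with the same noises, we get $\E\,\cW_2(\mu_v,\nu_v)^2\leqslant Cw^2$ for $v\leqslant1$ from Gronwall's lemma.

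Let $X$ be the solution started at $X_0$, and let $X'$ solve, for $v<u$,
\[
dX'_v=\Big(b(X_v,\mu_v)+\frac{X_v-X'_v}{u-v}\Big)dv+\sqrt2\,dB_v+\sum_\alpha\sigma_\alpha(X'_v)\,dW^\alpha_v .
\]
By It\^o's formula, $e(v)=\E|X_v-X'_v|^2$ satisfies $e'\leqslant(C-2/(u-v))e$. Hence $e(v)\leqslant C(1-v/u)^2w^2$. The drift of $X'$ equals $b(X'_v,\nu_v)+\gamma_v$, where
\[
\E|\gamma_v|^2\leqslant C(u-v)^{-2}e(v)+C\,\E\,\cW_2(\mu_v,\nu_v)^2\leqslant Cw^2/u^2 .
\]
So $X'$ extends continuously to time $u$, and $X'_u=X_u$. Given $W$, the law of $X'_u$ is $\mu_u$, and without $\gamma$ it would be $\nu_u$. The claim follows from \eqref{e.Gir}.
\end{proof}

For a function $g$ on $\cP$, let $|\nabla g|(\mu)=\limsup_{\nu\to\mu}|g(\nu)-g(\mu)|/\cW_2(\mu,\nu)$.

\begin{theorem}\label{t.qi}
Suppose that Assumptions \ref{A1} and \ref{A2} hold. For every $t>0$ there is $C_t<\infty$ such that for all $\mu,\nu\in\cP$,
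\begin{equation}\label{e.LH}
H\big(P_t(\nu,\cdot)\,\big|\,P_t(\mu,\cdot)\big)\leqslant C_t\,\cW_2(\mu,\nu)^2 .
\end{equation}
Moreover, the following statements hold.
\begin{itemize}
\item[(i)] For every bounded Borel function $f$ on $\cP$, the function $P_tf$ is Lipschitz with respect to $\cW_2$, and it satisfies the reverse Poincar\'e inequality
\[
|\nabla P_tf|^2\leqslant2C_t\big(P_tf^2-(P_tf)^2\big).
\]
In particular, $P_t$ is strong Feller.
\item[(ii)] There is a unique invariant probability measure $\Pi$. For $t\geqslant1$ and $\mu\in\cP$,
\[
\|P_t(\mu,\cdot)-\Pi\|_\TV+H\big(P_t(\mu,\cdot)\,\big|\,\Pi\big)\leqslant Ce^{-ct}.
\]
\item[(iii)] All the measures $P_t(\mu,\cdot)$, for $t>0$ and $\mu\in\cP$, are mutually absolutely continuous, and they are equivalent to $\Pi$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume $t\leqslant1$ in \eqref{e.LH}. Take $\widetilde W$ from Proposition \ref{p.steer} with $T=t$. The measures $P_t(\nu,\cdot)$ and $P_t(\mu,\cdot)$ are the images of $\Law(\widetilde W)$ and $\Law(W)$ under the same map $S_t(\mu,\cdot)$. By \eqref{e.Follmer} and \eqref{e.cost},
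\begin{equation}\label{e.LH0}
H\big(P_t(\nu,\cdot)\,\big|\,P_t(\mu,\cdot)\big)\leqslant C_t\,\E\,H\big(S_{t/3}(\mu,W)\,\big|\,S_{t/3}(\nu,W)\big).
\end{equation}
Lemma \ref{l.init} now gives \eqref{e.LH}.

The Lipschitz property in (i) follows from Pinsker's inequality. Put $w=\cW_2(\mu,\nu)$ and $V=P_tf^2(\mu)-(P_tf(\mu))^2$. For $\theta>0$, apply \eqref{e.DV} to $g=\pm\theta w(f-P_tf(\mu))$. As $w\to0$ this gives
\[
\frac{|P_tf(\nu)-P_tf(\mu)|}{w}\leqslant\frac{C_t}{\theta}+\frac\theta2V+O(w),
\]
and we optimize in $\theta$. Since $\cW_2$ is bounded, (ii) follows from \eqref{e.LH} exactly as in the proof of Theorem \ref{t.mix}. For fixed $t$, \eqref{e.LH} shows that all the measures $P_t(\mu,\cdot)$ have the same null sets. These are also the null sets of $\Pi=\int P_t(\nu,\cdot)\,\Pi(d\nu)$, which proves (iii).
\end{proof}

\subsection{Propagation of chaos}

The smoothing property lets us compare the two semigroups at all times, by telescoping.

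\begin{theorem}\label{t.chaos}
Suppose that Assumptions \ref{A1} and \ref{A2} hold. Let $f:\cP\to\R$ satisfy $|f(\mu)-f(\nu)|\leqslant\|\mu-\nu\|_{-\ell}$. Then for all $N\geqslant1$,
\[
\sup_{t\geqslant0}\ \sup_{\mu\in\cP_N}|P^N_tf(\mu)-P_tf(\mu)|\leqslant\frac{C}{\sqrt N},
\qquad
\Big|\int f\,d\Pi^N-\int f\,d\Pi\Big|\leqslant\frac{C}{\sqrt N}.
\]
\end{theorem}

\begin{proof}
Fix $\mu\in\cP_N$ and $v\in(0,1]$. Start both processes at $\mu$, and put $\eta=\mu^N_v$ and $\rho=S_v(\mu,W)$. Lemma \ref{l.conc} and the first bound in \eqref{e.comp1} give
\begin{equation}\label{e.LLN}
\E\Big[\Big\|\int\Psi\,d(\eta-\rho)\Big\|^2\,\Big|\,W\Big]\leqslant\frac{C}{N}\sup\|\Psi\|^2
\end{equation}
for every bounded Hilbert-valued $\Psi$, which may depend on $W$. With $\Psi(z)=\delta_z$ we obtain
\begin{equation}\label{e.step0}
|(P^N_v-P_v)f(\mu)|\leqslant CN^{-1/2}.
\end{equation}
We claim that for every bounded Borel function $g$,
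\begin{equation}\label{e.step1}
|(P^N_v-P_v)P_1g(\mu)|\leqslant CN^{-1/2}\osc g .
\end{equation}

Let $W'$ be a copy of $W$ independent of everything else, and put $\eta_u=S_u(\eta,W')$ and $\rho_u=S_u(\rho,W')$. By \eqref{e.LH0} and the inequalities of Pinsker and Jensen, it is enough to show that $\E\,H(\eta_{1/3}|\rho_{1/3})\leqslant C/N$. Write $\E'$ for conditional expectation given $(W,W')$. Let $\mathcal R_u$ be the transition kernel, from time $0$ to time $u$, of the diffusion with drift $b(\cdot,\rho_u)$ in the frozen noise $W'$. Then $\rho_u=\rho\mathcal R_u$, and we put $\bar\eta_u=\eta\mathcal R_u$.

Taking $\Psi(z)=\mathcal R_u(z,\cdot)$ in \eqref{e.LLN} gives $\E'\|\bar\eta_u-\rho_u\|_{-\ell}^2\leqslant C/N$. By \eqref{e.Gir},
\[
H(\eta_u|\bar\eta_u)\leqslant\frac{L^2}{4}\int_0^u\|\eta_{u'}-\rho_{u'}\|_{-\ell}^2\,du'.
\]
Pinsker's inequality and Gronwall's lemma then give $\E'\|\eta_u-\rho_u\|_{-\ell}^2\leqslant C/N$ for $u\leqslant1$. Consequently $\E'H(\eta_u|\bar\eta_u)\leqslant C/N$.

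Now take $u=1/3$, and let $\K$ be given by Lemma \ref{l.K} for the noise $W'$ on $[0,1/3]$. The densities $\eta_u$, $\bar\eta_u$, $\rho_u$ and $\mathcal R_u(z,\cdot)$ all take values in $[1/\K,\K]$. Using \eqref{e.LLN} in $L^2(\T)$, we get $\E'\|\bar\eta_u-\rho_u\|_{L^2}^2\leqslant C\K^2/N$. Also
\[
\|\eta_u-\bar\eta_u\|_{L^2}^2\leqslant4\K\int\big(\sqrt{\eta_u}-\sqrt{\bar\eta_u}\big)^2\,dx\leqslant4\K\,H(\eta_u|\bar\eta_u).
\]
Since $H(\eta_u|\rho_u)\leqslant\K\|\eta_u-\rho_u\|_{L^2}^2$, it follows that $\E\,H(\eta_u|\rho_u)\leqslant C\,\E\K^3/N$. This proves \eqref{e.step1}.

For $t>0$ write $t=v+n$ with $v\in(0,1]$ and $n$ a nonnegative integer. Then
\[
P^N_t-P_t=(P^N_v-P_v)P_n+\sum_{j=0}^{n-1}P^N_{t-j-1}(P^N_1-P_1)P_j .
\]
Apply this identity to $f$. The term containing $P_0$ is bounded by \eqref{e.step0}. For a term containing $P_j$ with $j\geqslant1$, use \eqref{e.step1} with $g=P_{j-1}f$. Theorem \ref{t.qi}(ii) gives $\osc P_{j-1}f\leqslant Ce^{-cj}$, so the sum is at most $CN^{-1/2}$. The second claim follows by letting $t\to\infty$.
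\end{proof}

\begin{example}\label{ex}
Let $b(x,\mu)=\int K(x,y)\,\mu(dy)$ for any smooth $K:\T\times\T\to\R^d$. Fix $s>5+d/2$ and $\varepsilon>0$, and let the $\sigma_\alpha$ run through the vector fields
\[
\varepsilon(1+|k|^2)^{-s/2}\cos(2\pi k\cdot x)\,e_i,\qquad\varepsilon(1+|k|^2)^{-s/2}\sin(2\pi k\cdot x)\,e_i,
\]
for $k\in\mathbb Z^d$ and $1\leqslant i\leqslant d$. Then Assumptions \ref{A1} and \ref{A2} hold. After a rescaling of time, this covers every positive temperature. It includes the noisy Kuramoto model and the other models of \cite{CGPS} with smooth potentials.

Suppose that the equation with $\varepsilon=0$ has two stationary solutions. By the law of large numbers, at each fixed time the laws of $\mu^N_t$ started near them become mutually singular as $N\to\infty$. So the mixing time tends to infinity. By Theorem \ref{t.mix}, it is bounded in $N$ as soon as $\varepsilon>0$.
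\end{example}

\begin{remark}\label{r.limits}
Both noises are needed in Theorem \ref{t.qi}. Without $W$, the heat kernel measures are point masses. Without $B$, a Dirac mass remains a Dirac mass, and a measure with a density keeps a density.

Our results are weaker than their counterparts in \cite{BGM} in two respects. We do not give the dependence of $C_t$ on $t$. We also bound the entropy of the Radon--Nikodym derivatives, and not their $L^p$ norms. The proof gives all moments of the energy of the shift in Proposition \ref{p.steer}, but no exponential moment. Finally, we have not proved that the constant in Theorem \ref{t.harnack} can be multiplied by $\cW_2(\mu,\nu)^2$ as in \eqref{e.LH}.
\end{remark}

\end{document}
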